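\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[mathscr]{eucal}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\ag}{\widehat{\mathfrak{g}}}
\newcommand{\ah}{\widehat{\mathfrak{h}}}
\newcommand{\W}{\mathscr{W}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Num}{Num}

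\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem*{MainTh}{Main Theorem}
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}[Th]{Remark}
\numberwithin{equation}{section}

\title[The converse of the Kac--Wakimoto conjecture]
{The converse of the Kac--Wakimoto conjecture on rational $W$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a simple $W$-algebra $\W_k(\g,f)$, with $\g$ any simple Lie
algebra and $f$ any nilpotent element, is lisse and rational only if it is
exceptional, provided that $k$ avoids an explicit finite set.
For $\g=\mathfrak{sl}_n$ only the critical level has to be excluded, and the
lisse condition alone forces $\W_k(\g,f)$ to be exceptional.
\end{abstract}

\maketitle

\section{Introduction}

The quantized Drinfeld--Sokolov reduction attaches a vertex algebra
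$\W^k(\g,f)$ to a simple Lie algebra $\g$, a nilpotent element $f\in\g$ and a
level $k\in\C$ \cite{KRW,KW04}. Kac and Wakimoto \cite{KW08} asked for the list
of all triples $(\g,f,k)$ for which the simple quotient $\W_k(\g,f)$ gives a
rational conformal field theory, and proposed a family of candidates.
In the generality of \cite{AvE} the family is as follows.
If $k$ is admissible, the associated variety of the simple affine vertex algebra
$L_k$ is the closure of a nilpotent orbit $\OO_k$ \cite{Ara15a}.
One calls $\W_k(\g,f)$ {\em exceptional} if $k$ is admissible and $f\in\OO_k$.

The Kac--Wakimoto conjecture, that these algebras are lisse and rational, is now
a theorem. They are lisse by \cite{Ara15a}. Rationality was obtained by Arakawa
for the Bershadsky--Polyakov algebras \cite{Ara13} and for principal $f$
\cite{Ara15b}, by Arakawa and van Ekeren in type $A$ and in further cases
\cite{AvE}, and by McRae in general \cite{McR}.
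The other half of the problem is whether the list is complete.
Some rational $W$-algebras are known at non-admissible levels \cite{AM18,Kaw},
and some lisse minimal and principal $W$-algebras of type $D$ were recently shown
not to be rational \cite{Log,AV}. One obstacle to a general result is that the
reduction of $L_k$ is often zero, in which case it says nothing about $\W_k(\g,f)$.
The purpose of this article is to prove the converse of the conjecture.

To formulate it, let $h$, $h^\vee$ and $r^\vee$ be the Coxeter number, the dual
Coxeter number and the lacing number of $\g$, and let ${}^Lh^\vee$ be the dual
Coxeter number of the Langlands dual ${}^L\g$. If $k+h^\vee=p/u$ with coprime
positive integers $p,u$, put
\[
(p_0,u_0)=\begin{cases}(h^\vee,\,h)&\text{if }(u,r^\vee)=1,\\
(h,\,r^\vee\,{}^Lh^\vee)&\text{otherwise.}\end{cases}
\]
Such a level is admissible when $p\ge p_0$. We call it {\em small} when $p<p_0$
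and $u<u_0$. Each $\g$ has only finitely many small levels.

\begin{MainTh}
Let $\g$ be a simple Lie algebra, $f\in\g$ any nilpotent element, and
$k\in\C$, $k\ne-h^\vee$.
\begin{enumerate}
\item Suppose that $k$ is not small. Then $\W_k(\g,f)$ is lisse and rational if and
only if it is exceptional.
\item Suppose that $\g=\mathfrak{sl}_n$ or $\mathfrak{sp}_4$. Then, with no further
condition on $k$, the following are equivalent: $\W_k(\g,f)$ is lisse; it is lisse and
rational; it is exceptional.
\end{enumerate}
\end{MainTh}

This solves the classification problem of \cite{KW08} completely in type $A$, and up to
finitely many cases for every other $\g$. For instance, the levels
$k=p/2-3$, $p=3,5,7,\dots$, of \cite{Ara13} are the only non-critical levels at which the
Bershadsky--Polyakov algebra is lisse. The small levels must be excluded in (1):
the minimal $W$-algebra of type $D_4$ at $k=-2$ is one-dimensional \cite{AM18}.
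Outside the types in (2) we do not determine which small levels give rational algebras.
There we obtain only the necessary condition of Theorem \ref{Th:cell}.

\smallskip
The proof has three steps. We first show that {\em every} simple $W$-algebra at
non-critical level is the reduction of a simple $\ag$-module, which need not be $L_k$
(Theorem \ref{Th:simple}). When the reduction of $L_k$ is nonzero this is the simplicity
predicted in \cite{KRW,KW08}; see \cite{Ara05,Ara07,AvE} for earlier cases.
If $k+h^\vee\in\Q_{>0}$, this module is labelled by an element $w$ of an affine Weyl
group. Next we show that $w$ lies in a finite two-sided cell if $\W_k(\g,f)$ is lisse
(Theorem \ref{Th:cell}). Finally, if $k$ is admissible and $w\ne1$, we construct a
$\W_k(\g,f)$-module on which $L_0$ is not semisimple (Theorem \ref{Th:log}).

Our use of left and right cells is modelled on the theory of primitive ideals of $U(\g)$,
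whose affine analogue goes back to Malikov and Frenkel \cite{MF}. That cells and
distinguished nilpotent orbits should govern the finiteness properties of $L_k$ was
conjectured by Shan, Yan and Zhao \cite{SYZ}.

\section{Simple $W$-algebras at non-critical levels}

Let $G$ be the simply connected group of $\g$, $\h$ a Cartan subalgebra, $W$ the Weyl
group and $P_+$ the set of dominant integral weights. Let $E_\mu$ be the simple $\g$-module
of highest weight $\mu\in P_+$, and $E_{\mu^*}$ its dual. Choose an
$\mathfrak{sl}_2$-triple $\{e,2x,f\}$ with $x\in\h$ dominant ($e=x=0$ if $f=0$), and
put $S_f=f+\g^e$. Let $\ag=\g[t,t^{-1}]\oplus\C K\oplus\C D$, and set
\[
\kappa=k+h^\vee\ne0,\qquad h_\mu=\frac{(\mu|\mu+2\rho)}{2\kappa}.
\]

Denote by $\KL_k$ the category of $\ag$-modules of level $k$ on which $D$ is semisimple
and $\g[t]$ is locally finite. It contains the Weyl modules $V_k(\mu)$ and their simple
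quotients $L_k(\mu)$, on which we let $D$ act as $-L_0$. We write $V^k=V_k(0)$ and
$L_k=L_k(0)$. The ideals of $V^k$ are its $\ag$-submodules. A singular vector of weight
$\mu$ in a proper submodule has degree $h_\mu\in\Z_{>0}$, so $V^k$ is simple unless
$\kappa\in\Q_{>0}$.

Let $H^\bullet_f$ be the BRST cohomology attached to $f$ and the Dynkin grading, and
$H_f=H_f^0$. We abbreviate $\W^k=\W^k(\g,f)=H_f(V^k)$ and $\W_k=\W_k(\g,f)$.
If $M\in\KL_k$ is a module over a quotient $V$ of $V^k$, then $H_f(M)$ is an
$H_f(V)$-module. We grade $H_f(M)$ by $-D-x$ plus the conformal weight of the ghosts, and
write $\ch H_f(M)$ for its graded dimension in a variable $q$. The operator $L_0$ of $\W^k$
is the sum of this degree and the endomorphism $H_f(L_0+D)$.
We write $X_V$ for the associated variety of a vertex algebra $V$.
Recall that $\W_k$ is {\em lisse} if $X_{\W_k}$ is a point, and {\em rational} if every
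$\frac12\Z_{\ge0}$-gradable module is completely reducible.

\begin{Th}[\cite{KRW,KW04,Ara15a}]\label{Th:BRST}$ $
\begin{enumerate}
\item $\W^k$ is $\frac12\Z_{\ge0}$-graded, $\W^k_0=\C\1$, and $\ch\W^k$ is independent
of $k$. The space $\W^k_1$ has a basis represented by cocycles $j_1,\dots,j_m$ which are
given by formulas independent of $k$ and are killed by $L_1$.
\item $H_f^i(M)=0$ for $i\ne0$ and $M\in\KL_k$. Thus $H_f$ is exact on $\KL_k$.
\item $\ch H_f(V_k(\mu))=q^{h_\mu}\tr_{E_\mu}(q^{-x})\ch\W^k$.
\item If $V$ is a quotient of $V^k$, then $X_{H_f(V)}=X_V\cap S_f$, and $H_f(V)\neq0$ if
and only if $f\in X_V$.
\end{enumerate}
\end{Th}

In particular $H_f(V_k(\mu))$ and $H_f(L_k(\mu))$ lie in degrees
$h_\mu-\mu(x)+\frac12\Z_{\ge0}$. If $\kappa>0$, then $h_\mu-\mu(x)\to\infty$ as
$|\mu|\to\infty$. The next lemma is a form, for characters, of the compatibility of $H_f$
with integrable modules found in \cite{ACF}.

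\begin{Lem}\label{Lem:add}
Let $\kappa\in\Q_{>0}$. Suppose that $M\in\KL_k$ has finite-dimensional $D$-eigenspaces,
on which $L_0+D$ is nilpotent, and write $\ch M=\sum_\mu a_\mu\ch V_k(\mu)$.
For every integrable highest weight $\ag$-module $E$,
\[
\ch H_f(M\otimes E)=\tr_E(q^{-D-x})\sum_\mu a_\mu\ch H_f(V_k(\mu)).
\]
In particular $\ch H_f(M)$ depends only on $\ch M$, and $H_f(M)=0$ implies
$H_f(M\otimes E)=0$.
\end{Lem}

\begin{proof}
The series $\tr_E(q^{-D-x})$ has finite coefficients and is bounded below
\cite[Proposition 11.4]{Kac}. The module $V_k(\mu)\otimes E$ is induced from the
$\g[t]$-module $E_\mu\otimes E$, so it has an increasing filtration by Weyl modules.
Hence the formula holds for $M=V_k(\mu)$ by Theorem \ref{Th:BRST}.

Fix a degree $a$, and choose $R$ so that the Weyl modules with $h_\mu>R$ contribute only
in degrees $>a$. Let $M_d$ be the $d$-eigenspace of $-D$. If $M_d=0$ for all $d\le R$, then
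$M$ has an increasing filtration by quotients of such Weyl modules, and both sides vanish
in degrees $\le a$. Otherwise take a nonzero map $V_k(\mu)\to M$ with $h_\mu$ minimal.
The finite sequence $(\dim M_d)_{d\le R}$ is lexicographically smaller for its kernel and
for its cokernel. Both sides are additive in exact sequences, so by induction they agree in
degrees $\le a$.
\end{proof}

Let $\cD\in\KL_k$ be the module induced from the $\g[t]$-module $\C[G[[t]]]$. This is the
algebra of chiral differential operators on $G$, and $\cD_f=H_f(\cD)$ is the equivariant
$W$-algebra.

\begin{Th}[{\cite{AG,GMS,Zhu08}, \cite[\S\S5--6]{Ara18}, \cite{AM21}}]\label{Th:cdo}$ $
\begin{enumerate}
\item $\cD$ is a $\Z_{\ge0}$-graded vertex algebra whose degree zero part is $\C[G]$.
It contains commuting copies of $V^k$ and $V^{-k-2h^\vee}$, and the sum of their Sugawara
vectors is a conformal vector. The non-negative modes of the second copy act on
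$\C[G[[t]]]$ by right translations.
\item The vertex algebra $\cD_f$ is simple for every $f$, including $f=0$.
\end{enumerate}
\end{Th}

For a $\frac12\Z$-graded conformal vertex algebra on which $L_1$ is locally nilpotent, put
\[
Y^o(a,z)=Y(e^{zL_1}e^{\pi iL_0}z^{-2L_0}a,z^{-1})=\sum_n a^o_{(n)}z^{-n-1}.
\]
A pairing of modules is {\em invariant} if $(a_{(n)}b,v)=(b,a^o_{(n)}v)$. The following is
the criterion of Li \cite{Li94} (see also \cite{Roi}). We recall the proof because our
grading is not bounded below.

\begin{Lem}\label{Lem:form}
Let $A$ be such a vertex algebra, and suppose that it is simple. If there is a functional
$\varepsilon\ne0$ on $A$ with $\varepsilon L_0=\varepsilon L_1=0$, then $A$ has a
non-degenerate invariant form with $(\1,v)=\varepsilon(v)$.
\end{Lem}

\begin{proof}
The formal computations of \cite[\S5.2]{FHL} give $\partial_zY^o(b,z)=[Y^o(b,z),L_1]$ and
\[
Y^o(a_{(n)}b,z)=\operatorname{Res}_{\zeta}\bigl((\zeta-z)^nY^o(b,z)Y^o(a,\zeta)
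-(-z+\zeta)^nY^o(a,\zeta)Y^o(b,z)\bigr).
\]
By the first identity a power of $\partial_z$ kills $\varepsilon(Y^o(b,z)v)$, which is
therefore a polynomial in $z$. Let $(b,v)$ be its constant term. Apply the second identity
to $v$ and then apply $\varepsilon$. The last term has no negative powers of $\zeta$, and
the constant term in $z$ of what remains gives the invariance. Both radicals of the form are
proper ideals, hence zero.
\end{proof}

\begin{Pro}\label{Pro:dual}
For every $\mu\in P_+$ there is a non-degenerate $\W^k$-invariant pairing between
$H_f(L_k(\mu))$ and $H_f(L_k(\mu^*))$.
\end{Pro}

\begin{proof}
Write $a_n^R$ ($a\in\g$) and $L_n^R$ for the modes of the second affine algebra and of its
Sugawara vector. They are $V^k$-endomorphisms of $\cD$. On $\cD_f$ we have
$L_n=L_n^{\W}+L_n^R$, where $L_n^{\W}$ comes from $\W^k$. Put
\[
\cA=\bigcap_{a\in\g}\ker a_1^R,\qquad \cB=\sum_{a\in\g}\im a_{-1}^R,\qquad
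\cC=\cD\Big/\Bigl(\cB+\sum_{a\in\g}\im a_0^R\Bigr).
\]
By exactness, the same formulas applied to $\cD_f$ give $H_f(\cA)$, $H_f(\cB)$ and
$H_f(\cC)$. Since $t\g$ generates $t\g[t]$, the module $\cA$ is induced from $\C[G]$, so that
\begin{equation}\label{eq:A}
\cA=\bigoplus_{\mu\in P_+}V_k(\mu)\otimes E_{\mu^*}.
\end{equation}

{\em Step 1.} The operators $L_0^R$ and $L_1^R$ are respectively locally finite and locally
nilpotent on $\cD$, hence on $\cD_f$. The same holds for $L_0^\W$ and $L_1^\W$, because every
finitely generated submodule of $\cD$ has a finite filtration by quotients of Weyl modules.
Let $\cD_f^{a,b}$ be the joint generalized eigenspace of $(L_0^\W,L_0^R)$ with eigenvalue
$(a,b)$. We claim that it is finite-dimensional. Filter it by the largest $n$ such that the
degree $n$ part $U_n$ of $U(t\g[t])$, acting on the right, does not kill a given vector.
The $n$-th layer embeds in $\Hom(U_n,H_f(\cA)^{a,b-n})$. By \eqref{eq:A}, only those $\mu$
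contribute for which
\[
n=b+h_\mu\in\Z_{\ge0},\qquad a-h_\mu+\mu(x)\in\tfrac12\Z_{\ge0}.
\]
These conditions bound $|h_\mu|$ by a linear function of $|\mu|$. Hence there are finitely
many such $\mu$, and the claim follows.

{\em Step 2.} Suppose that $\cD_f$ has a functional $\varepsilon$ as in Lemma
\ref{Lem:form}. For the resulting form the spaces $\cD_f^{a,b}$ are mutually orthogonal, and
$a_1^R$ is adjoint to $-a^R_{-1}$. By Step 1, $H_f(\cA)$ and $H_f(\cB)$ are the orthogonal
complements of each other. Therefore the form descends to a non-degenerate form on
$H_f(\cA/(\cA\cap\cB))$.

{\em Step 3.} For $f=0$, let $\varepsilon$ be the $G\times G$-equivariant projection
$\cD\to\C[G]\to\C$. By the Sugawara formula $\varepsilon L_1=0$, so Step 2 applies.
On $\C[G]$, which generates $\cA$, the form is the non-degenerate form
$\varepsilon(\phi\psi)$. Hence its radical on $\cA$ is the largest graded submodule that
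meets $\C[G]$ trivially. We conclude that
\begin{equation}\label{eq:AC}
\cA/(\cA\cap\cB)=\bigoplus_{\mu\in P_+}L_k(\mu)\otimes E_{\mu^*},\qquad \cC\cong(V^k)',
\end{equation}
where $(V^k)'$ is the contragredient module.

{\em Step 4.} Let $f$ be arbitrary. By Step 2 and \eqref{eq:AC} it remains to construct
$\varepsilon$. We have $\ch H_f(\cC)=\ch\W^k$. This follows from Lemma \ref{Lem:add} if
$\kappa\in\Q_{>0}$, and from $\cC\cong V^k$ otherwise. Let $\varepsilon$ be the surjection
$\cD_f\to H_f(\cC)\to H_f(\cC)_0\cong\C$. It kills the image of $L_0^\W$, and by the Sugawara
formula also those of $L_0^R$ and $L_1^R$. We must check that $L_1^\W H_f(\cC)_1=0$.

Let $\widetilde V$ be the universal affine vertex algebra over $\C[[\epsilon]]$ at level
$k+\epsilon$. Its invariant form is non-degenerate once $\epsilon$ is inverted, so
$\widetilde V\subset\widetilde V'\subset\widetilde V[\epsilon^{-1}]$. Thus
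$\cC\cong\epsilon^{-1}\widetilde V'/\widetilde V'$ is a subquotient of
$Z=\widetilde V[\epsilon^{-1}]/\widetilde V$. All subquotients of $Z$ are unions of iterated
extensions of objects of $\KL_k$, so $H_f$ is exact on them. The successive quotients of the
filtration $\epsilon^{-n}\widetilde V/\widetilde V$ of $Z$ are copies of $V^k$. Hence
$H_f(Z)_1$ is spanned by the classes of the $\epsilon^{-n}j_i$, and $L_1^\W$ kills it by
Theorem \ref{Th:BRST}(1). The same is then true of its subquotient $H_f(\cC)_1$.
\end{proof}

\begin{Th}\label{Th:simple}
There are ideals $J\subset I\subset V^k$ and $\lam\in P_+$ such that $I/J\cong L_k(\lam)$ and
\[
\W_k\cong H_f(V^k/J)\cong H_f(L_k(\lam)).
\]
If $H_f(L_k)\ne0$, then $\lam=0$.
\end{Th}

\begin{proof}
Since $\dim\W^k_0=1$, exactly one composition factor $I/J\cong L_k(\lam)$ of $V^k$ satisfies
$H_f(L_k(\lam))_0\ne0$. This follows from Lemma \ref{Lem:add} if $\kappa\in\Q_{>0}$, and is
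trivial otherwise. If $H_f(L_k)\ne0$, this factor is $L_k$. The ideal $H_f(I)$ of $\W^k$
contains $\1$. Hence $H_f(L_k(\lam))$ equals $A=H_f(V^k/J)$, a nonzero quotient of $\W^k$.

The Chevalley involution shows that $L_k(\lam^*)$ is also a composition factor of $V^k$, and
$H_f(L_k(\lam^*))_0\neq0$ by Proposition \ref{Pro:dual}. Therefore $\lam^*=\lam$, and $A$ has
a non-degenerate invariant form. A proper ideal of $A$ vanishes in degree $0$. It is thus
orthogonal to $\1$, and by invariance to all of $A$. So $A$ is simple.
\end{proof}

We keep the notation $J$ and $\lam$ for the rest of the article.

\section{Simple $W$-algebras at rational levels}

In this section $\kappa=p/u$ with coprime positive integers $p,u$. The real roots $\beta$ of
$\ag$ with $\langle k\Lam_0,\beta^\vee\rangle\in\Z$ form a root system $\Delta_k$. Its simple
roots are the simple roots $\alpha_1,\dots,\alpha_r$ of $\g$ together with
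\[
\beta_0=\begin{cases}u\delta-\theta&\text{if }(u,r^\vee)=1,\\
(u/r^\vee)\delta-\theta_s&\text{otherwise,}\end{cases}
\]
where $\theta$ and $\theta_s$ are the highest root and the highest short root. Accordingly
$\beta_0^\vee$ is $uK-\theta^\vee$ or $uK-\theta_s^\vee$. The Weyl group $\sW$ of $\Delta_k$
is an irreducible affine Weyl group, of finite index in the Weyl group $\widehat W$ of $\ag$.
The words dominant and regular will refer to $\Delta_k$.

For $\eta\in\ah^*$ let $M(\eta)$ and $L(\eta)$ be the Verma module and the simple module of
highest weight $\eta-\widehat\rho$, where $\widehat\rho=\rho+h^\vee\Lam_0$. Put
\[
X=\{\bar\eta+(\kappa+n)\Lam_0+a\delta\ ;\ \bar\eta\in\h^*\text{ integral},\
n\in\Z_{\ge0},\ a\in\R\}.
\]
Each $\sW$-orbit in $X$ contains a unique dominant element $\eta$, whose stabilizer
$\sW_\eta$ is a finite parabolic subgroup. Let $\sW^\eta$ be the set of $y\in\sW$ that are
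longest in $y\sW_\eta$. The $L(y\eta)$ with $y\in\sW^\eta$ are the simple objects of a direct
summand $\cO_\eta$ of the category $\cO$ \cite{DGK}. Such an $L(y\eta)$ is
$\g[t]$-locally finite exactly when $y$ belongs to
\[
\sW^+=\{y\in\sW\ ;\ s_{\alpha_i}y>y\text{ for }i=1,\dots,r\}.
\]
Let $\xi$ be the dominant element of $\sW(k\Lam_0+\widehat\rho)$. Then $V^k\in\cO_\xi$, and
we define $w\in\sW^+\cap\sW^\xi$ by
\[
L_k(\lam)=L(w\xi).
\]
The level $k$ is admissible if and only if $k\Lam_0+\widehat\rho$ is regular dominant.

Let $C_z=\sum_yP_{y,z}(1)\,y$, $z\in\sW$, be the Kazhdan--Lusztig basis of $\Z\sW$.
Its structure constants are non-negative. We extend functions on $\sW$ linearly to $\Z\sW$,
and define the function $c_y$ by $c_y(C_z)=\delta_{y,z}$. Any function $c$ is the pointwise
finite sum $\sum_zc(C_z)c_z$. Set $\ch(c,\eta)=\sum_{z\in\sW}c(z)\ch M(z\eta)$.

\begin{Th}[{\cite[Theorem 1.1]{KT}}]\label{Th:KT}
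If $\eta\in X$ is dominant and $y\in\sW^\eta$, then $\ch L(y\eta)=\ch(c_y,\eta)$.
\end{Th}

If $y\notin\sW^\eta$, then $ys>y$ for some simple reflection $s\in\sW_\eta$. In this case
$c_y(zs)=-c_y(z)$ for all $z$, and so $\ch(c_y,\eta)=0$.

We recall the translation functors \cite{DGK,KT}. Let $\eta,\eta'\in X$ be dominant with
$\eta'(K)>\eta(K)$, and let $E$ be the integrable highest weight module having $\eta'-\eta$ as
an extremal weight. For $M\in\cO_\eta$ let $T_\eta^{\eta'}M$ be the component of $M\otimes E$
in $\cO_{\eta'}$. This functor is exact and commutes with the duality of $\cO$. For $v\in\sW$,
\[
|v\eta'-\eta|^2=|\eta'-\eta|^2+2(\eta'-v\eta'|\eta)\ge|\eta'-\eta|^2,
\]
with equality only if $v\eta'\in\sW_\eta\eta'$. So \cite[Proposition 11.4]{Kac} shows that
$v\eta'-\eta$ is a weight of $E$ only in that case, and then it is extremal. Consequently
\begin{equation}\label{eq:T}
\text{$T_\eta^{\eta'}M(y\eta)$ has a Verma flag with factors $M(\nu)$,
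$\nu\in y\sW_\eta\eta'$, each once.}
\end{equation}
If $\eta$ is regular and $y\in\sW^{\eta'}$, it follows that $T_\eta^{\eta'}L(y\eta)=L(y\eta')$.
If $\eta'$ is regular and $y\in\sW^\eta$, it follows that
\begin{equation}\label{eq:out}
[T_\eta^{\eta'}L(y\eta):L(z\eta')]=\sum_{v\in\sW_\eta}c_y(C_zv),
\end{equation}
which equals $|\sW_\eta|$ for $z=y$.

We now decide when $H_f$ kills a simple module. Let $d(\eta)=\prod(\eta|\alpha)$, the product
over the positive roots $\alpha$ of $\g$ with $\alpha(x)=0$. Multiply the Weyl character
formula by its denominator, differentiate once in the direction of each of these roots, and
evaluate at $q^{-x}$. The denominator vanishes there to order $\deg d$, so we get
\[
\tr_{E_\mu}(q^{-x})=
\frac{\sum_{g\in W}\sgn(g)\,d(g(\mu+\rho))\,q^{-\langle g(\mu+\rho),x\rangle}}
{\sum_{g\in W}\sgn(g)\,d(g\rho)\,q^{-\langle g\rho,x\rangle}}.
\]
By Lemma \ref{Lem:add}, applied after shifting $D$ by a constant, and Theorem \ref{Th:KT},
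there is a nonzero series $\Psi$, depending only on $f$, such that
\begin{equation}\label{eq:chi}
\ch H_f(L(y\eta))=\Psi\,\chi(c_y,\eta),\qquad
\chi(c,\eta)=\sum_{z\in\sW}c(z)\,d(z\eta)\,q^{-\langle z\eta,D+x\rangle},
\end{equation}
for all dominant $\eta\in X$ and $y\in\sW^+\cap\sW^\eta$. Let $\sW_x$ be the stabilizer of
$D+x$ in $\sW$, which is finite. We say that a function $c$ on $\sW$ is {\em $f$-null} if
\[
\sum_{v\in\sW_x}c(vz)\;d\circ v=0\qquad\text{for all }z\in\sW,
\]
as polynomials on $\ah^*$. Note that the space of $f$-null functions is stable under right
translations.

\begin{Pro}\label{Pro:null}
Let $\eta\in X$ be dominant and $y\in\sW^+\cap\sW^\eta$. Then $H_f(L(y\eta))=0$ if and only if
$c_y$ is $f$-null.
\end{Pro}

\begin{proof}
If $c_y$ is $f$-null, the sum in \eqref{eq:chi} vanishes on each coset $\sW_xz$.

Conversely, let $H_f(L(y\eta))=0$. By Lemma \ref{Lem:add} and \eqref{eq:out} we have
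$H_f(L(y\eta'))=0$, and so $\chi(c_y,\eta')=0$, for all regular dominant $\eta'\in X$ of higher
level. The points $\eta'/\eta'(K)$ are dense in the simplex $\Sigma$ of real dominant weights
of level one modulo $\delta$.

Fix $z\in\sW$. For $z'\notin\sW_xz$, the affine function
$\nu\mapsto\langle z\nu-z'\nu,D+x\rangle$ on $\Sigma$ is not zero. It equals
$\frac12|\overline{z'\nu}-x|^2-\frac12|\overline{z\nu}-x|^2$, where the bar denotes
restriction to $\h\cong\h^*$. So it tends to $\infty$ uniformly on $\Sigma$ with the length of
$z'$. Thus only finitely many of these functions have zeros in $\Sigma$. If $\eta'/\eta'(K)$
avoids these zeros, then $\sum_{v\in\sW_x}c_y(vz)d(vz\eta')$ is a coefficient of
$\chi(c_y,\eta')$, and hence is zero. This expression is a homogeneous polynomial in $\eta'$
modulo $\delta$, and it vanishes on a dense subset of $\Sigma$. Therefore it vanishes
identically.
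\end{proof}

Recall that $y\le_Lz$ (resp.\ $y\le_Rz$) if $C_y$ occurs in $C_aC_z$ (resp.\ $C_zC_a$) for
some $a\in\sW$. The associated equivalence classes are the left and right cells. If $y\le_Lz$
(resp.\ $y\le_Rz$), then every right (resp.\ left) descent of $z$ is one of $y$. In particular
$\sW^\xi$ is a union of left cells, and $\sW^+$ is a union of right cells.

\begin{Pro}\label{Pro:right}
If $y\in\sW^+$, $c_y$ is $f$-null and $y\le_Rz$, then $c_z$ is $f$-null.
\end{Pro}

\begin{proof}
Choose $a$ with $c_y(C_zC_a)>0$. The function $c=c_y(\,\cdot\,C_a)$ is $f$-null. It equals
$\sum_{z'}m_{z'}c_{z'}$, where $m_{z'}=c_y(C_{z'}C_a)\ge0$ vanishes unless $z'\in\sW^+$.
For regular dominant $\eta\in X$ we obtain
\[
\sum_{z'}m_{z'}\ch H_f(L(z'\eta))=\Psi\,\chi(c,\eta)=0.
\]
Hence $H_f(L(z\eta))=0$, and Proposition \ref{Pro:null} applies.
\end{proof}

Left cells control the action of the ideal $J$. The proof uses localization of highest weight
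modules as in \cite{Mat}, together with spectral flow as in \cite{Ara13}.

\begin{Pro}\label{Pro:left}
If $y\in\sW^\xi$ and $w\le_Ly$, then $L(y\xi)$ is a $V^k/J$-module.
\end{Pro}

\begin{proof}
For $M\in\cO$ put $\Num M=\ch M/\ch M(0)$, so that $\Num M(\nu)=e^\nu$. The set
$\widehat W\xi$ is a finite union of orbits of integral Weyl groups. Each of these has a
highest element, and each $\nu\in\widehat W\xi$ lies below only finitely many others.
Hence every formal sum $\sum_{\nu\in\widehat W\xi}a_\nu e^\nu$ can be written uniquely as
$\sum_\nu m_\nu\Num L(\nu)$, and each $m_\nu$ depends on finitely many of the coefficients
$a_{\nu'}$. Let $\mathcal K$ be the space of sums such that $m_\nu=0$ unless $L(\nu)$ is a
$V^k/J$-module. We claim that $\mathcal K$ is $\widehat W$-stable.

Let $L=L(\nu)$, $\nu\in\widehat W\xi$, be a $V^k/J$-module. Let $\alpha$ be a simple root of
$\ag$, and $F$ the Chevalley generator of weight $-\alpha$. It suffices to show that
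$s_\alpha\Num L\in\mathcal K$. If $F$ is locally nilpotent on $L$, then
$s_\alpha\Num L=-\Num L$. Otherwise $F$ is injective on $L$, and we form the Ore localization
$L_F=L[F^{-1}]\supset L$. It is a smooth module, because for $a\in\ag$ the sum
\[
aF^{-n}=\sum_{j\ge0}\binom{n+j-1}{j}F^{-n-j}(\operatorname{ad}F)^j(a)
\]
has a bounded number of nonzero terms.

By the commutator formula, $\operatorname{ad}F$ preserves the span of the modes of elements of
$J$, and is locally nilpotent on it. If $b$ is such a mode and $v\in L_F$, then
\[
F^nbv=\sum_j\binom nj(\operatorname{ad}F)^j(b)\,F^{n-j}v=0\qquad(n\gg0),
\]
since $F^{n-j}v\in L$ in every term with $(\operatorname{ad}F)^j(b)\neq0$. So $bv=0$, and
$L_F/L$ is a $V^k/J$-module.

Let $L'$ be the twist of $L_F/L$ by an automorphism of $\ag$ lifting $s_\alpha$. We take for it
the composite of an element of $G$ and a spectral flow. Both preserve the class of
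$V^k/J$-modules, the latter by \cite{Li97}. Write $\ch L=B/(1-e^{-\alpha})$ with
$B=\ch(L/FL)$. Then $\ch(L_F/L)=B\sum_{n\ge1}e^{n\alpha}$, whence
\[
\ch L'=s_\alpha(B)\,\frac{e^{-\alpha}}{1-e^{-\alpha}}=s_\alpha(\Num L)\ch M(0).
\]
Thus $L'\in\cO$ and $s_\alpha\Num L=\Num L'\in\mathcal K$. This proves the claim.

Now $L(w\xi)=I/J$ is a $V^k/J$-module, so $\sum_zc_w(z)e^{z\xi}\in\mathcal K$. By the claim and
Theorem \ref{Th:KT}, for every $a\in\sW$ the space $\mathcal K$ contains
\[
\sum_{z\in\sW}c_w(C_az)e^{z\xi}=\sum_{z\in\sW^\xi}c_w(C_aC_z)\Num L(z\xi).
\]
It remains to choose $a$ with $c_w(C_aC_y)\ne0$.
\end{proof}

\begin{Th}[{\cite{Lus2}, \cite[Theorems 4.8 and 8.1]{Lus4}}]\label{Th:Lus}$ $
\begin{enumerate}
\item $\sW$ has finitely many left cells. A left cell and a right cell in the same two-sided
cell intersect.
\item There is a ring with basis $\{t_y\}_{y\in\sW}$ and non-negative structure constants such
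that $t_yt_z\ne0$ if and only if $y\sim_Lz^{-1}$. If $t_v$ occurs in $t_yt_z$, then
$v\sim_Ry$, $v\sim_Lz$, $t_z$ occurs in $t_{y^{-1}}t_v$, and $t_y$ occurs in $t_vt_{z^{-1}}$.
\item The two-sided cells of $\sW$ are in bijection with the unipotent classes of a simple
algebraic group with Weyl group $W$. The finite cells correspond to the distinguished classes.
\end{enumerate}
\end{Th}

\begin{Th}\label{Th:cell}
If $\W_k$ is lisse, then the two-sided cell of $w$ is finite.
\end{Th}

\begin{proof}
Let $\Gamma$ be the intersection of the left cell and the right cell of $w$, and let
$y\in\Gamma$. Then $y\in\sW^+\cap\sW^\xi$, so $L(y\xi)=L_k(\mu_y)$ with pairwise distinct
$\mu_y\in P_+$. By Proposition \ref{Pro:left}, $H_f(L(y\xi))$ is a module over
$H_f(V^k/J)=\W_k$. It is nonzero by Propositions \ref{Pro:null} and \ref{Pro:right}, because
$H_f(L(w\xi))\ne0$. Its lowest conformal weight is at least $h_{\mu_y}-\mu_y(x)$.
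As $\W_k$ is lisse, its Zhu algebra is finite-dimensional \cite{Zhu96,DSK}, so only finitely
many lowest conformal weights can occur. Hence $\Gamma$ is finite.

Let $z$ lie in the two-sided cell of $w$. By Theorem \ref{Th:Lus}(1) we can choose $a,b$ from a
finite set independent of $z$ so that $a\sim_Rw$, $a\sim_Lz^{-1}$, $b\sim_Lw$ and
$b^{-1}\sim_Lz$. By Theorem \ref{Th:Lus}(2) the product $t_at_zt_b$ is nonzero and contains
some $t_y$ with $y\in\Gamma$. Then $t_z$ occurs in $t_{a^{-1}}t_yt_{b^{-1}}$. This leaves
finitely many possibilities for $z$.
\end{proof}

\begin{Rem}
Formula \eqref{eq:chi} gives $\ch\W_k=\Psi\,\chi(c_w,\xi)$ for every $f$. Together with
Theorem \ref{Th:BRST}(4), Proposition \ref{Pro:null} also describes the nilpotent elements of
$X_{L_k}$ in terms of Kazhdan--Lusztig polynomials.
\end{Rem}

\section{Simple $W$-algebras at admissible levels}

In this section $k$ is admissible, so that $\xi=k\Lam_0+\widehat\rho$ is regular dominant.
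For a positive integer $n$ put $\xi'=\xi+n\Lam_0$ and $T=T_\xi^{\xi'}$. Thus $TM$ is a summand
of $M\otimes E$, where $E$ is the simple affine vertex algebra of level $n$. The functor $T$
sends $M(y\xi)$, its dual, and $L(y\xi)$ to the corresponding modules for $\xi'$. It preserves
composition multiplicities, and is therefore faithful.

By \cite{RW}, $L(y\xi)$ has a projective cover $\mathbf P(y\xi)$ in $\cO_\xi$. It has a finite
Verma flag, in which $M(z\xi)$ occurs $[M(z\xi):L(y\xi)]=P_{z,y}(1)$ times. The same holds for
$\xi'$. We need the following standard consequence.

\begin{Lem}\label{Lem:sub}
Let $M\in\cO_\xi$. Every submodule of $TM$ is of the form $TM_1$ with $M_1\subset M$.
\end{Lem}

\begin{proof}
On homomorphisms from $\mathbf P(y\xi)$ to a dual Verma module, $T$ is injective, and hence
bijective by a comparison of dimensions. Since $L(z\xi')$ embeds in a dual Verma module, any
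nonzero map $T\mathbf P(y\xi)\to L(z\xi')$ is $T(g)$ for a map $g$ with simple image. So
$T\mathbf P(y\xi)$ has the simple head $L(y\xi')$, and by its character it is
$\mathbf P(y\xi')$. The injection
$\Hom(\mathbf P(y\xi),M)\to\Hom(\mathbf P(y\xi'),TM)$ is then bijective, both sides having
dimension $[M:L(y\xi)]$. Finally, every submodule of $TM$ is a sum of images of the
$\mathbf P(y\xi')$.
\end{proof}

The module $TV^k$ is a quotient of $M(\xi')$ generated by $\1\otimes\1$. In other words, it is
the image of the diagonal homomorphism $V^{k+n}\to V^k\otimes E$. Let $J'\subset V^{k+n}$ be
the inverse image of $J\otimes E$. Its image is $TJ$.

\begin{Pro}\label{Pro:descent}
Let $M\in\cO_\xi$. If $TM$ is a $V^{k+n}/J'$-module, then $M$ is a $V^k/J$-module.
\end{Pro}

\begin{proof}
Consider the space of $v\in M\otimes E$ such that $Y(b,z)v=0$ for all $b\in TJ$. It is a graded
$V^k\otimes E$-submodule. Indeed, for such $v$ and $b$ and any $a\in V^k\otimes E$, locality
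shows that a power of $z-\zeta$ kills $Y(b,z)Y(a,\zeta)v\in(M\otimes E)((z))((\zeta))$, so this
series is zero. Since $E$ is simple, the submodule has the form $M_1\otimes E$. It contains
$TM$, so $T(M/M_1)=0$ and $M_1=M$.

Thus $TJ$ lies in the annihilator of $M\otimes E$. This is an ideal of $V^k\otimes E$, and so
equals $J_1\otimes E$, where $J_1$ is the annihilator of $M$. From $TJ\subset TJ_1$ and
faithfulness we get $J\subset J_1$.
\end{proof}

Let $N$ denote the nilpotent part of the Casimir operator on a module in $\cO_\xi$. It is
$2\kappa$ times the nilpotent part of $L_0$.

\begin{Lem}\label{Lem:ext}
Let $s$ be a simple reflection of $\sW$ with $ws<w$.
\begin{enumerate}
\item There is an extension $0\to M(ws\xi)\to U\to M(w\xi)\to0$ in $\cO_\xi$ such that
$N(U)\cong M(w\xi)$. In particular it does not split.
\item $\dim\Ext^1_{\cO}(M(w\xi'),M(ws\xi'))\le1$.
\end{enumerate}
\end{Lem}

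\begin{proof}
(1) There is an embedding $\iota:M(w\xi)\to M(ws\xi)$ \cite{KK}. Choose $\gamma\in\ah^*$ with
$2(ws\xi-w\xi|\gamma)=1$. Let $M_1=M(ws\xi+\epsilon\gamma)$ and $M_2=M(w\xi+\epsilon\gamma)$ be
the Verma modules over $\C[\epsilon]$, and put
\[
\widetilde U=\{(a,b)\in M_1\oplus M_2\ ;\ a\bmod\epsilon=\iota(b\bmod\epsilon)\}.
\]
We have an exact sequence $0\to\epsilon M_1\to\widetilde U\to M_2\to0$ of free
$\C[\epsilon]$-modules. So $U=\widetilde U/\epsilon\widetilde U$ is an extension of the
required shape, and $\ah$ acts on it semisimply. The eigenvalues of the Casimir operator on
$M_1$ and $M_2$ differ by $\epsilon$. Hence $N$ is induced by $(a,b)\mapsto(\epsilon a,0)$.
This is the composite of the projection $U\to M(w\xi)$, the map $\iota$, and the inclusion
$M(ws\xi)\to U$.

(2) The kernel $R$ of $\mathbf P(w\xi')\to M(w\xi')$ has a flag whose factors are $M(z\xi')$
with $z<w$, and $z=ws$ occurs once. A nonzero map $M(z\xi')\to M(ws\xi')$ requires $z\ge ws$,
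and so $z=ws$. Thus $\Hom(R,M(ws\xi'))$, which surjects onto the $\Ext$ group, has dimension
at most one.
\end{proof}

\begin{Th}\label{Th:log}
Let $k$ be admissible and $H_f(L_k)=0$. Then $\W_k$ has a graded module, bounded below and with
finite-dimensional components, on which $L_0$ is not semisimple. In particular $\W_k$ is not
rational.
\end{Th}

\begin{proof}
The hypothesis gives $w\ne1$. Choose a simple reflection $s$ with $ws<w$, and a dominant
$\eta\in X$ with $\sW_\eta=\{1,s\}$ and $\eta(K)>\kappa$. Such a weight exists at every
sufficiently high level, because the coefficients of $\theta^\vee$ in the simple coroots have
greatest common divisor one, and so do those of $\theta_s^\vee$. Choose $n$ so that
$\xi'(K)>\eta(K)$, and set
\[
U'=T_\eta^{\xi'}M(w\eta),\qquad Q'=T_\eta^{\xi'}L(w\eta)=T_\eta^{\xi'}T_\xi^\eta L(w\xi).
\]
The module $Q'$ is a summand of the tensor product of $L(w\xi)$ with an integrable module of
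level $n$. Since $J$ kills $L(w\xi)$, the ideal $J'$ kills $Q'$.
Moreover $Q'$ is a self-dual quotient of $U'$, and by \eqref{eq:out}
\begin{equation}\label{eq:mult}
[Q':L(w\xi')]=2,\qquad [Q':L(ws\xi')]=c_w(C_{ws}C_s)=1.
\end{equation}

By \eqref{eq:T} there is an exact sequence $0\to M(ws\xi')\to U'\to M(w\xi')\to0$. We claim
that it does not split. Otherwise $Q'=Q_1+Q_2$, where $Q_1$ and $Q_2$ are quotients of
$M(ws\xi')$ and $M(w\xi')$ respectively. By \eqref{eq:mult}, $Q'/Q_2\ne0$. So $L(ws\xi')$ is a
quotient of $Q'$, and by self-duality also a submodule. This submodule contains the highest
weight vector of $Q_1$, so $Q_1=L(ws\xi')$. But then $[Q':L(w\xi')]\le1$, a contradiction.

Let $U$ be as in Lemma \ref{Lem:ext}(1). By Lemma \ref{Lem:sub} the extension $TU$ does not
split, and so $TU\cong U'$ by Lemma \ref{Lem:ext}(2). Applying Lemma \ref{Lem:sub} again, we
find a quotient $Q$ of $U$ with $TQ\cong Q'$. It is a $V^k/J$-module by Proposition
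\ref{Pro:descent}. Its composition factors are labelled by elements of $\sW^+$, as those of
$Q'$ are, so $Q\in\KL_k$. Thus $H_f(Q)$ is a $\W_k$-module. It is bounded below with
finite-dimensional components by Lemma \ref{Lem:add}.

We have $[U:L(w\xi)]=1+P_{ws,w}(1)=2=[Q:L(w\xi)]$. Hence $L(w\xi)$ does not occur in the kernel
of $U\to Q$. As it occurs in $N(U)$, it occurs in $N(Q)$. Since $H_f(L(w\xi))=\W_k\neq0$,
exactness gives $H_f(N(Q))\ne0$. This is the image of the nilpotent part of $L_0$ on $H_f(Q)$.
\end{proof}

\section{Proof of Main Theorem}

We shall use two further known results.

\begin{Th}[\cite{Ara15a,McR}]\label{Th:known}
Let $k$ be admissible. Then $X_{L_k}=\overline{\OO}_k$, and the orbit $\OO_k$ is principal if
and only if $u\ge u_0$. For $f\in\OO_k$ the vertex algebra $\W_k(\g,f)$ is lisse and rational.
\end{Th}

\begin{Th}[\cite{FF,AFO}]\label{Th:FF}
If $r^\vee(k+h^\vee)({}^Lk+{}^Lh^\vee)=1$, then the principal $W$-algebras of $\g$ at level $k$
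and of ${}^L\g$ at level ${}^Lk$ are isomorphic as graded vertex algebras.
\end{Th}

By Theorem \ref{Th:known}, only the necessity of being exceptional has to be shown. Theorems
\ref{Th:BRST}(4) and \ref{Th:simple} give
\begin{equation}\label{eq:X}
X_{\W_k}=X_{L_k}\cap S_f\qquad\text{whenever }f\in X_{L_k}.
\end{equation}
Recall also that $\dim(\overline\OO\cap S_f)=\dim\OO-\dim Gf$ for any nilpotent orbit $\OO$
with $f\in\overline\OO$.

If $\kappa\notin\Q_{>0}$, then $L_k=V^k$ and $X_{\W_k}=S_f$, so $\W_k$ is not lisse.
From now on let $\kappa=p/u$.

\smallskip
(1) Suppose that $\W_k$ is lisse and rational.

First let $k$ be admissible. Theorem \ref{Th:log} gives $H_f(L_k)\ne0$, that is,
$f\in\overline{\OO}_k$. Since $\W_k$ is lisse, \eqref{eq:X} forces $f\in\OO_k$. This proves
(1) at admissible levels for every $\g$.

Now let $k$ be neither admissible nor small, so that $p<p_0$ and $u\ge u_0$. We derive a
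contradiction. The heights of $\theta$ and $\theta_s$ are $h-1$ and ${}^Lh^\vee-1$. Hence
$u\ge u_0$ means that $\langle\beta_0,D+\rho^\vee\rangle>0$. By \cite{KK}, a composition factor
$L_k(\mu)\ne L_k$ of $V^k$ has highest weight $k\Lam_0-\gamma$, where $\gamma$ is a nonzero sum
of positive roots of $\Delta_k$. Therefore
\[
h_\mu-\mu(\rho^\vee)=\langle\gamma,D+\rho^\vee\rangle>0.
\]
For a principal nilpotent element we have $x=\rho^\vee$, so the principal reduction of
$L_k(\mu)$ vanishes in degree zero. By Theorem \ref{Th:simple} the principal reduction of $L_k$
is nonzero, and so $X_{L_k}$ contains the nilpotent cone. Since $\W_k$ is lisse, \eqref{eq:X}
shows that $f$ is principal.

By Theorem \ref{Th:FF}, the simple principal $W$-algebra of ${}^L\g$ at level ${}^Lk$ is lisse
and rational. The numerator and denominator of ${}^Lk+{}^Lh^\vee$ are $(u,r^\vee p)$ if
$(u,r^\vee)=1$, and $(u/r^\vee,p)$ otherwise. In both cases $u\ge u_0$ says that ${}^Lk$ is
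admissible, and $p<p_0$ says that $\OO_{{}^Lk}$ is not principal. This contradicts the
admissible case for ${}^L\g$.

\smallskip
(2) Suppose that $\g=\mathfrak{sl}_n$ or $\mathfrak{sp}_4$ and that $\W_k$ is lisse. In types
$A$ and $C_2$ the only distinguished unipotent class is the regular one. By Theorem
\ref{Th:Lus}(3), the only finite two-sided cell of $\sW$ is then $\{1\}$, and Theorem
\ref{Th:cell} gives $w=1$. Since $w\in\sW^\xi$, the weight $\xi$ is regular. Since $L(\xi)$ is
a composition factor of $V^k$ and $\xi$ is the highest element of its orbit, we have
$\xi=k\Lam_0+\widehat\rho$. Thus $k$ is admissible and $H_f(L_k)=\W_k\ne0$. As before,
\eqref{eq:X} forces $f\in\OO_k$, so $\W_k$ is exceptional. \qed

\end{document}
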